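\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\HT}{\mathrm{HT}}
\newcommand{\ACA}{\mathrm{ACA}}
\newcommand{\rs}{{\upharpoonright}}

\begin{document}

\title[Hindman's theorem and the third jump]{A recursive coloring function whose solutions for Hindman's theorem compute $\emptyset'''$ and are not $\Pi^0_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 03D80; Secondary 03B30, 05D10}

\begin{abstract}
We construct a recursive finite coloring such that every solution for Hindman's theorem computes $\emptyset'''$ and no solution is $\Sigma^0_4$ or $\Pi^0_4$. The previous lower bounds were that solutions can be made to compute $\emptyset'$ and can be kept out of $\Pi^0_3$. Two colors suffice to exclude $\Sigma^0_4$ solutions. We also obtain new lower bounds for sums of at most two, three, four and five numbers.
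\end{abstract}

\maketitle

\section{Introduction}

Reverse mathematics measures a theorem by the set existence axioms needed to prove it. For a Ramsey-type theorem, the main step is usually to find out how complicated the solutions of a recursive instance have to be. The model is Jockusch's analysis \cite{Jockusch} of Ramsey's theorem. For $n\geq2$, a recursive coloring of $n$-tuples always has an infinite $\Pi^0_n$ homogeneous set, it need not have a $\Sigma^0_n$ one, and it can force all such sets to compute $\emptyset^{(n-2)}$. No comparable picture is known for the following theorem.

\begin{theorem}[Hindman, 1974 \cite{Hindman}]
For every coloring $c$ of the positive integers in finitely many colors, there is an infinite set $A$ such that $c$ is constant on the set $FS(A)$ of nonempty finite sums of distinct elements of $A$.
\end{theorem}

Such a set $A$ is a \emph{solution to $c$ for $\HT$}. If $c$ is only required to be constant on the set $FS^{\leq k}(A)$ of sums of at most $k$ distinct elements, the infinite set $A$ is a \emph{solution to $c$ for $\HT^{\leq k}$}. The basic bounds go back to 1987.

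\begin{theorem}[Blass, Hirst, and Simpson \cite{BHS}]
Every recursive finite coloring has a solution for $\HT$ recursive in $\emptyset^{(\omega+1)}$. There is a recursive coloring all of whose solutions compute $\emptyset'$, and there is one without $\Delta^0_2$ solutions.
\end{theorem}

Correspondingly, $\HT$ lies between $\ACA_0$ and $\ACA_0^+$. Towsner \cite{Towsner} gave a simpler proof in $\ACA_0^+$. The coding of $\emptyset'$ was extended to $\HT^{\leq3}$ by Dzhafarov, Jockusch, Solomon, and Westrick \cite{DJSW}, and to $\HT^{\leq2}$ by Carlucci, Ko\l odziejczyk, Lepore, and Zdanowski \cite{CKLZ}. The work closest to ours improves the $\Delta^0_2$ bound.

\begin{theorem}[Liao \cite{Liao}]
There is a recursive finite coloring without $\Pi^0_3$ solutions for $\HT$, and there is one without $\Delta^0_3$ solutions for $\HT^{\leq3}$.
\end{theorem}

In the other direction, Liu and Patey \cite{LiuPatey} recently proved that for any non-arithmetic set $C$, every arithmetic coloring has a solution that does not compute $C$. They list the coding of $\emptyset'$ and Liao's $\Pi^0_3$ bound as the best known lower bounds. We improve both.

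\begin{theorem}\label{thm:main}
There is a recursive coloring $c$ in finitely many colors such that every solution to $c$ for $\HT$ computes $\emptyset'''$ and is neither $\Sigma^0_4$ nor $\Pi^0_4$.
\end{theorem}

In particular, every solution to $c$ has degree strictly above $\mathbf{0}'''$. Part of the theorem needs only two colors.

\begin{theorem}\label{thm:two}
There is a recursive coloring in two colors without $\Sigma^0_4$ solutions for $\HT$.
\end{theorem}

Other parts need only short sums.

\begin{theorem}\label{thm:bounded}
The coloring $c$ in Theorem \ref{thm:main} can be chosen so that:
\begin{enumerate}
\item no solution for $\HT^{\leq2}$ is $\Sigma^0_3$;
\item no solution for $\HT^{\leq3}$ is $\Pi^0_3$;
\item no solution for $\HT^{\leq4}$ is $\Sigma^0_4$;
\item every solution for $\HT^{\leq5}$ computes $\emptyset'''$.
\end{enumerate}
\end{theorem}

In the numbering of the arXiv version of \cite{Liao}, Theorem \ref{thm:two} answers Question 1 and the second half of Question 3, and Theorem \ref{thm:bounded}(2) answers Question 2. We do not decide whether every recursive coloring has an arithmetic solution, nor whether $\ACA_0$ proves $\HT$.

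We use Liao's method of requests, together with the priority argument of \cite{BHS,Liao} in which the $u$th requirement has $2^u$ candidates. Summing over the gaps of a binary expansion is an idea of \cite{BHS}. The new ingredient is a sum over gaps which is additive up to an error of three terms, and whose error retains information about $\emptyset'''$.

In Section 2 we construct this sum and prove Theorem \ref{thm:two}. Sections 3 and 4 prove the $\Pi^0_4$ bound and the coding of $\emptyset'''$ for sets satisfying a sparseness condition. Section 5 removes that condition, and Section 6 lists open questions.

\section{Proof of $\Sigma^0_4$ unsolvability}

Let $K=\emptyset'$, with a recursive enumeration $K_0\subseteq K_1\subseteq\cdots$ by finite sets. Strings are finite and binary, $\sigma\preceq\tau$ means that $\tau$ extends $\sigma$, and $X\rs b$ is the string of the first $b$ bits of $X$. For a string $\sigma$, let $\sigma'$ be the string of the same length such that $\sigma'(e)=1$ iff $\Phi_e^\sigma(e)$ halts within $|\sigma|$ steps. Viewed as finite sets, the strings $(X\rs b)'$ increase with $b$ and have union $X'$. Put
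\[
\kappa_1(b,s)=K_s\rs b,\qquad \kappa_2(b,s)=(K_s\rs b)',
\]
and define $\kappa_i(b,\infty)$ in the same way with $K$ in place of $K_s$. For $i\in\{1,2\}$ and each $a$, we have $\kappa_i(b,\infty)\rs a=\emptyset^{(i)}\rs a$ for all large $b$.

The first two items below follow \cite{BHS,Liao}.

\begin{definition}
Let $x=2^{t_0}+\dots+2^{t_m}$ with $t_0<\dots<t_m$.
\begin{enumerate}
\item Put $\lambda(x)=t_0$, $\mu(x)=t_m$ and $B^n=\{x:\mu(x)=n\}$. Write $x\ll y$ if $\mu(x)<\lambda(y)$. The \emph{gaps} of $x$ are the pairs $(t_{j-1},t_j)$.
\item A set has \emph{weak apartness} if $\mu$ is injective on it and $\lambda$ takes each value at most twice on it.
\item The number $x$ is \emph{long} if $K_{\mu(x)}\rs\lambda(x)=K\rs\lambda(x)$. A set is \emph{good} if it is infinite, has weak apartness, and consists of long numbers.
\item A number $y$ is \emph{far from} $x$ if $x\ll y$, $y$ is long, and
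\[
K_{\lambda(y)}\rs\mu(x)=K\rs\mu(x),\qquad (K\rs\lambda(y))'\rs\mu(x)=K'\rs\mu(x).
\]
\end{enumerate}
\end{definition}

Along a good set $\lambda$ tends to infinity. Hence all but finitely many of its elements are far from any given number, and it computes $K$.

The next lemma is \cite[Lemmas 2.3 and 3.1]{Liao}, with arbitrary increments.

\begin{lemma}\label{lem:request}
Let $\Gamma$ be a finite abelian group. Suppose that $R(n,w)\in B^n$ and $g(n,w)\in\Gamma$ are given for all $n<\lambda(w)$. Then there is a $\Gamma$-valued function $f$ with
\[
f(R(n,w)+w)=f(w)+g(n,w)\qquad\text{whenever }n<\lambda(w).
\]
The values of $f$ on $B^s$ can be computed uniformly from the values of $R$ and $g$ for $w\in B^s$.
\end{lemma}

\begin{proof}
For $w\in B^s$ and $n<\lambda(w)$, join $w$ to $w+R(n,w)$. This edge stays in $[w,w+2^{n+1})$ and connects its two halves. It is the only edge that does so: edges with smaller $n$ stay within a half, and edges with larger $n$ leave the interval. By induction on $n\leq s$, each interval $[w,w+2^n)$ with $w\in B^s$ and $2^n\mid w$ spans a tree. So $B^s$ is a tree. Put $f(2^s)=0$ and extend $f$ along its edges.
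\end{proof}

Taking $\Gamma=\mathbb Z/2$ and $g=1$, a recursive $R$ gives a recursive coloring $c$ in two colors with $c(R(n,w)+w)\neq c(w)$ for all $n<\lambda(w)$. We call it the \emph{coloring requested by} $R$.

\subsection*{Strategy}

To defeat a set $A$ that is r.e.\ in $X$, it is enough to have a recursive function which outputs long initial segments of $X$ at suitable numbers $w\in FS(A)$. Then $R(n,w)$ can name an element of $A$. Liao obtains $X=\emptyset''$ by using $\lambda(w)$ and $\mu(w)$ as the variables of a double limit.

A third variable is available at a gap between two summands of $w$, but a coloring cannot locate such a gap. So we attach a guess to every gap and add all the guesses modulo $3$. In a sum of three similar numbers, the gaps inside the summands cancel and the gaps between them survive.

The difficulty is that later digits must be allowed to correct earlier guesses. We let each digit correct at most one guess, which keeps the error small. We also let each guess remember its predecessor, so that the error cannot erase the right answer.

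\subsection*{Preparation for construction}

Fix $i\in\{1,2\}$, and let $w$ have exponents $t_0<\dots<t_m$. For $1\leq k\leq m$, the $k$th \emph{step} of $w$ goes from $t_{k-1}$ to $t_k$. Let
\[
e_k=\min(K_{t_k}\setminus K_{t_{k-1}}),
\]
with $\min\emptyset=\infty$. The $k$th step \emph{hits} the gap $(a,b)=(t_{j-1},t_j)$ if $j<k$ and $a\leq e_k<b$. A step hits at most one gap.

Each gap $(a,b)$ carries a pair of strings of length $a$, called its \emph{state}. The initial state is $[\rho,\rho]$, where $\rho=\kappa_i(b,b)\rs a$. Going through the steps in order, whenever the $k$th step hits the gap we replace its state $[\rho_0,\rho_1]$ by
\[
[\rho_1,\ \kappa_i(b,t_k)\rs a].
\]
Let $N_i(w)$ be the formal sum of the final states of all gaps of $w$. This is a recursive function of $w$, with values in the free abelian group on pairs of strings. For $x\ll y$ put
\[
D_i(x,y)=N_i(x+y)-N_i(x)-N_i(y).
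\]
If $h$ maps strings to a set $V$, we write $hN_i(w)$ and $hD_i(x,y)$ for the elements of $\mathbb Z^{V\times V}$ obtained by replacing each $[\rho_0,\rho_1]$ with $[h(\rho_0),h(\rho_1)]$.

For a number $y$, let $s_1<\dots<s_q$ be the endpoints $t_k$ of those steps of $y$ with $e_k<\lambda(y)$. Put $\alpha_i(y)=\kappa_i(\lambda(y),t)$, where $t$ is the next to last entry of the list $\lambda(y),\lambda(y),s_1,\dots,s_q$.

\begin{lemma}\label{lem:cross}
If $y$ is far from $x$, then
\begin{equation}\label{eq:cross}
D_i(x,y)=[\alpha,\beta]+[\gamma,\delta]-[\varepsilon,\gamma],
\end{equation}
where $\alpha=\alpha_i(y)\rs\mu(x)$ and $\beta=\emptyset^{(i)}\rs\mu(x)$. The strings $\gamma,\delta,\varepsilon$ have length at least $\lambda(x)$, depend only on $x$, and can be computed from $x$ with oracle $\emptyset^{(i)}$. Moreover, $D_i(x,y+z)=D_i(x,y)$ for every $z\gg y$.
\end{lemma}

\begin{proof}
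The gaps of $x+y$ are those of $x$, the middle gap $(\mu(x),\lambda(y))$, and those of $y$. The gaps of $y$ have the same final states in $x+y$ as in $y$.

Every step of $y$ has $e_k\geq\mu(x)$, because $K_{\lambda(y)}\rs\mu(x)=K\rs\mu(x)$. So it hits no gap of $x$, and it hits the middle gap exactly when $e_k<\lambda(y)$. Let $t$ be the last entry of the list defining $\alpha_i(y)$. Since $y$ is long, $K_t\rs\lambda(y)=K\rs\lambda(y)$. The final state of the middle gap is therefore $[\alpha,\beta]$.

It remains to consider the step from $\mu(x)$ to $\lambda(y)$. It hits a gap $(a,b)$ of $x$ exactly when $a\leq\min(K\setminus K_{\mu(x)})<b$. If there is such a gap, let $[\varepsilon,\gamma]$ be its final state in $x$. Its final state in $x+y$ is then $[\gamma,\delta]$, where $\delta=\kappa_i(b,\infty)\rs a$. If there is none, take $\gamma=\delta=\varepsilon=\beta$. This proves \eqref{eq:cross}.

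Finally, $y+z$ is also far from $x$, and $\alpha_i(y+z)=\alpha_i(y)$ because $y$ is long.
\end{proof}

We call $\alpha,\beta,\gamma,\delta,\varepsilon$ the \emph{five strings} of $(x,y)$. The repetition of $\gamma$ in \eqref{eq:cross} is what prevents the loss of $\beta$.

\begin{lemma}\label{lem:trace}
Let $d=[\alpha,\beta]+[\gamma,\delta]-[\varepsilon,\gamma]$, with entries in any set. At most three pairs have a nonzero coefficient in $d$. These coefficients lie in $\{-1,1,2\}$, and $\beta$ is an entry of one of these pairs.
\end{lemma}

\begin{proof}
Only the last claim needs proof. If $[\alpha,\beta]\neq[\varepsilon,\gamma]$, the coefficient of $[\alpha,\beta]$ is $1$ or $2$. Otherwise $\gamma=\beta$ and $d=[\beta,\delta]$.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $A$ be good, $i\in\{1,2\}$, and $r$ an odd prime. There is a sequence $x_0,x_1,\dots$ in $A$, with $x_l$ far from $x_k$ whenever $k<l$, such that the following holds for every recursive map $h$ from strings to a finite set.

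For all sufficiently large $k$ and all $l>k$, the values of $h$ at the five strings of $(x_k,x_l)$ and the residue of $hN_i(x_k)$ modulo $r$ are independent of $k$ and $l$. Let $d_h$ be the resulting value of $hD_i(x_k,x_l)$, and let $\varphi_h$ be the resulting residue of $hN_i(x_k)+d_h$. Then for all sufficiently large $k$ and all $q\geq1$,
\begin{equation}\label{eq:sum}
hN_i(x_k+\dots+x_{k+q-1})\equiv q\varphi_h-d_h\pmod r.
\end{equation}
\end{lemma}

\begin{proof}
Start with a sequence in $A$ in which each term is far from all earlier terms. There are countably many maps $h$. Apply Ramsey's theorem for pairs to each in turn, and take a diagonal subsequence. By Lemma \ref{lem:cross} and induction on $q$,
\[
N_i(x_k+\dots+x_{k+q-1})=\sum_{l=k}^{k+q-1}N_i(x_l)+\sum_{l=k}^{k+q-2}D_i(x_l,x_{l+1}).
\]
This gives \eqref{eq:sum}.
\end{proof}

We call such a sequence \emph{$(i,r)$-regular}. It is used only in verifications, so its complexity does not matter.

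We now define the guessing functions. Let $h_m(\sigma)$ be the first $m$ bits of $\sigma'$, padded with zeros if necessary. For an odd prime $r$, consider the pairs whose coefficient in $h_mN_2(w)$ is nonzero modulo $r$. If there are at most three of them, let $L^r_m(w)$ be the set of their entries. Otherwise let $L^r_m(w)=\emptyset$. Thus $|L^r_m(w)|\leq6$. For a string $\tau$, put
\[
T^{r,\tau}_M(w)=\{\sigma\in2^M:\tau\preceq\sigma\text{ and }\sigma\rs m\in L^r_m(w)\text{ for all }m\leq M\}.
\]
Take the largest $M\leq\mu(w)$ for which this set is nonempty, and let $G_{r,\tau}(w)$ be the longest common initial segment of its members. If there is no such $M$, let $G_{r,\tau}(w)$ be the empty string.

Let $G_0,G_1,\dots$ be a uniformly recursive list consisting of all the functions $G_{r,\tau}$ and the function $w\mapsto\kappa_2(\lambda(w),\mu(w))$.

\begin{definition}
A set $W$ \emph{reveals} a set $X$ if there is $j$ such that for every $m$, some $w\in W$ satisfies $\lambda(w)>m$ and $X\rs m\preceq G_j(w)$.
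\end{definition}

\begin{lemma}\label{lem:reveal}
Let $A$ be good.
\begin{enumerate}
\item $A$ reveals $\emptyset''$.
\item Let $(x_k)$ be a $(2,r)$-regular sequence in $A$, and let $q\geq1$ satisfy $q\varphi_{h_m}\equiv0\pmod r$ for all $m$. Then the set of numbers $w_k=x_k+\dots+x_{k+q-1}$ reveals $\emptyset'''$.
\item The set $W(A)=\{x+y+z:x,y,z\in A,\ x\ll y\ll z\}$ reveals $\emptyset'''$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\kappa_2(\lambda(x),\mu(x))=(K\rs\lambda(x))'$ for long $x$. Part (3) is the case $r=q=3$ of (2).

For (2), fix $m$. When $k$ is large, $h_mN_2(w_k)\equiv-d_{h_m}\pmod r$, and the string $\beta=\emptyset''\rs\mu(x_k)$ satisfies $h_m(\beta)=\emptyset'''\rs m$. By Lemma \ref{lem:trace}, $L^r_m(w_k)$ is eventually a fixed set $L_m$ containing $\emptyset'''\rs m$.

The rest is the bounded-width argument familiar from frequency computation (compare \cite{Trakhtenbrot}). The tree
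\[
T=\{\sigma:\sigma\rs m\in L_m\text{ for all }m\leq|\sigma|\}
\]
has at most six nodes on each level. So it has at most six infinite paths, and one of them is $\emptyset'''$. Choose an initial segment $\tau$ of $\emptyset'''$ that no other path extends.

Given $m$, K\"onig's lemma provides $M\geq\max(m,|\tau|)$ such that all nodes of $T$ of length $M$ extending $\tau$ also extend $\emptyset'''\rs m$. For large $k$, these nodes form the nonempty set $T^{r,\tau}_M(w_k)$, and $\mu(w_k)\geq M$. If $M'\geq M$, every member of $T^{r,\tau}_{M'}(w_k)$ extends one of them. Hence $\emptyset'''\rs m\preceq G_{r,\tau}(w_k)$ for all large $k$.
\end{proof}

\subsection*{Construction}

For $u=\langle e,j\rangle$, run $\Phi_e^{G_j(w)}(u)$ for $|G_j(w)|$ steps. If it outputs the canonical index of a set with at most $2^u$ elements, call this set $F_u(w)$. Otherwise let $F_u(w)=\emptyset$.

For $n<\lambda(w)$, find the least $u<\lambda(w)$ with $F_u(w)\cap B^n\neq\emptyset$, and let $R(n,w)$ be the least element of this intersection. If there is no such $u$, let $R(n,w)=2^n$. Let $c_\Sigma$ be the coloring requested by $R$.

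\subsection*{Verification}

\begin{lemma}\label{lem:sigma}
Suppose that $A$ is infinite and r.e.\ in $X$, and that $W$ reveals $X$. Then there is $x\in A$ such that $c_\Sigma(x+w)\neq c_\Sigma(w)$ holds for numbers $w\in W$ with arbitrarily large $\lambda(w)$.
\end{lemma}

\begin{proof}
Choose $e$ such that for every $u$, $\Phi_e^X(u)$ is the canonical index of a set of $2^u$ elements of $A$ with distinct values of $\mu$. Let $j$ witness that $W$ reveals $X$, put $u=\langle e,j\rangle$, and let $F$ be the set given by $\Phi_e^X(u)$.

There are $w\in W$ with $F_u(w)=F$ and $\lambda(w)$ arbitrarily large. For such $w$, the sets $F_{u'}(w)$ with $u'<u$ have fewer than $2^u$ elements altogether. So for some $x\in F$ they all miss $B^{\mu(x)}$. If $\lambda(w)>\max(u,\mu(x))$, then $R(\mu(x),w)=x$, and hence $c_\Sigma(x+w)\neq c_\Sigma(w)$. Since $F$ is finite, a single $x$ works for arbitrarily large $\lambda(w)$.
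\end{proof}

\begin{theorem}\label{thm:sigma}
Let $A$ be good. If $A$ is $\Sigma^0_3$, then $c_\Sigma$ is not constant on $FS^{\leq2}(A)$. If $A$ is $\Sigma^0_4$, then $c_\Sigma$ is not constant on $FS^{\leq4}(A)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:reveal}, we may apply Lemma \ref{lem:sigma} to $(X,W)=(\emptyset'',A)$ in the first case and to $(X,W)=(\emptyset''',W(A))$ in the second. When $\lambda(w)>\mu(x)$, the number $x$ is not one of the summands of $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $A$ be an infinite $\Sigma^0_4$ set. Every infinite subset of $A$ has $2^t$ elements that are congruent modulo $2^t$, and their sum is divisible by $2^t$. So there are $y_0\ll y_1\ll\cdots$ which are sums of pairwise disjoint finite subsets of $A$. For each $k$, the number $y_k+y_l$ is long for all large $l$. We can therefore choose $k_0<l_0<k_1<l_1<\cdots$ so that $A^*=\{y_{k_t}+y_{l_t}:t\in\mathbb N\}$ is good.

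Apply Lemma \ref{lem:sigma} to $A$, $X=\emptyset'''$ and $W=W(A^*)$. The resulting $x\in A$ is used in at most one element of $A^*$, and that element is not a summand of $w$ once $\lambda(w)$ is large. Then $w$ and $x+w$ both lie in $FS(A)$, and $c_\Sigma$ gives them different colors.
\end{proof}

\section{Proof of $\Pi^0_4$ unsolvability with weak apartness}

\subsection*{Strategy}

Let $A$ have weak apartness and be co-r.e.\ in $X$. As Liao observed, $X$ can find the element of $A\cap B^n$ if there is one, but cannot decide whether there is one. Following \cite{Liao}, we use a first round of requests to construct the function that issues the second round. Our first round differs from Liao's in that it reaches the desired value with two summands, in place of a long chain.

For this to work, single elements of $A$ must reveal $X$. This is automatic for good $A$ and $X=\emptyset''$. For $X=\emptyset'''$ we enforce it by a further coloring: if some $\varphi_{h_m}$ is nonzero, then the sums in \eqref{eq:sum} run through all residues in one coordinate, and a request can exploit this.

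\subsection*{Construction}

For a string $\sigma$, let $S_e(\sigma,n)$ be the set of $x\in B^n$ for which $\Phi_e^\sigma(x)$ does not halt within $|\sigma|$ steps. It shrinks as $\sigma$ is extended. Look for the shortest $\tau\preceq\sigma$ with $|S_e(\tau,n)|\leq1$. If $\tau$ exists and $S_e(\tau,n)=\{x\}$, put $Q_e(\sigma,n)=x$. Otherwise put $Q_e(\sigma,n)=2^n$.

For $u=\langle e,j\rangle$ and $y<\lambda(w)$, let $C_u(y,w)$ consist of the first $2^u$ numbers $n<y$ with $S_e(G_j(w)\rs y,n)\neq\emptyset$, or of all such $n$ if there are fewer. Here a string shorter than $y$ is its own restriction.

Fix $n$. For $y<\lambda(w)$, find the least $u=\langle e,j\rangle<y$ with $n\in C_u(y,w)$, and put
\[
P_n(y,w)=Q_e(G_j(w),y)\in B^y,\qquad V_n(y,w)=Q_e(G_j(w),n)\in B^n.
\]
If there is no such $u$, use $2^y$ and $2^n$ respectively. Identify $B^n$ with $\mathbb Z/2^n$ by taking residues. Lemma \ref{lem:request} gives a function $R_n$ with values in $B^n$ such that
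\begin{equation}\label{eq:Rn}
R_n(P_n(y,w)+w)\equiv R_n(w)-R_n(P_n(y,w))+V_n(y,w)\pmod{2^n}
\end{equation}
for all $y<\lambda(w)$. This is not circular: we define $R_n$ on $B^s$ by recursion on $s$, and $P_n(y,w)\in B^y$ with $y<s$ whenever $w\in B^s$. The function $(n,w)\mapsto R_n(w)$ is recursive. Let $c_\Pi$ be the coloring it requests.

For the second coloring, let $r_n$ be the least prime with $r_n\geq2^n+4$. A \emph{coordinate} is a pair of strings of a common length $m$. Order the coordinates by $m$ and then lexicographically.

Given $n<\lambda(w)$, look for the first coordinate with $m\leq\mu(w)$ whose coefficient in $h_mN_2(w)$ is congruent modulo $r_n$ to a number $\rho\in[2,r_n-3]$. Let $R^*(n,w)$ be the element of $B^n$ congruent to $\rho$ modulo $2^n$. If there is no such coordinate, let $R^*(n,w)=2^n$. Let $c_*$ be the coloring requested by $R^*$.

\subsection*{Verification, part 1}

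\begin{lemma}\label{lem:pi}
Suppose that $A$ has weak apartness, is co-r.e.\ in $X$, and reveals $X$. Then $c_\Pi$ is not constant on $FS^{\leq3}(A)$.
\end{lemma}

\begin{proof}
Let $A$ be the complement of the domain of $\Phi_e^X$. For each $n$, we have $S_e(X\rs t,n)=A\cap B^n$ for all large $t$. If $A\cap B^n=\{x\}$, then $Q_e(\sigma,n)=x$ for every $\sigma$ that extends a sufficiently long initial segment of $X$.

Choose $j$ and $w_0,w_1,\ldots\in A$ with $\lambda(w_k)>k$ and $X\rs k\preceq G_j(w_k)$. Put $u=\langle e,j\rangle$, and let $C$ consist of the first $2^u$ numbers $n$ with $A\cap B^n\neq\emptyset$. Passing to a subsequence, assume that $R_n(w_k)$ is independent of $k$ for each $n\in C$.

Choose $x=w_k$ with $k$ so large that $\lambda(x)>\max(C\cup\{u\})$ and, writing $y=\mu(x)$,
\[
S_e(X\rs y,n)=A\cap B^n\qquad\text{for all }n\leq\max C.
\]
Then choose $w=w_l$ with $l$ so large that $x\ll w$, $X\rs y\preceq G_j(w)$, and $Q_e(G_j(w),n)$ is the element of $A\cap B^n$ for every $n\in C\cup\{y\}$.

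Now $C_u(y,w)=C$. The sets $C_{u'}(y,w)$ with $u'<u$ have fewer than $2^u$ elements altogether, so some $n\in C$ lies in none of them. For this $n$ we have $P_n(y,w)=x$, and $V_n(y,w)$ is the element $z$ of $A\cap B^n$. Since $R_n(w)=R_n(x)$, equation \eqref{eq:Rn} gives $R_n(x+w)=z$. As $n<\lambda(x+w)$, we conclude that $c_\Pi(z+x+w)\neq c_\Pi(x+w)$.
\end{proof}

\subsection*{Verification, part 2}

\begin{lemma}\label{lem:drift}
If $A$ is good and $c_*$ is constant on $FS(A)$, then $A$ reveals $\emptyset'''$.
\end{lemma}

\begin{proof}
Fix $z\in A$, put $n=\mu(z)$ and $r=r_n$, and take a $(2,r)$-regular sequence $(x_k)$ in $A$. By Lemma \ref{lem:reveal}(2) with $q=1$, it suffices to show that $\varphi_{h_m}\equiv0\pmod r$ for all $m$.

Suppose not, and let $p$ be the first coordinate at which one of these vectors is nonzero. Let $m$ be the length of its strings. The interval $[2,r-3]$ contains at least $2^n$ integers, so it contains some $\rho\equiv z\pmod{2^n}$. Since $r$ is prime, there is $q\geq1$ such that $q\varphi_{h_m}-d_{h_m}$ has coefficient $\rho$ modulo $r$ at $p$.

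Let $w=x_k+\dots+x_{k+q-1}$ with $k$ large. By \eqref{eq:sum} and Lemma \ref{lem:trace}, the coefficient at every coordinate before $p$ is congruent to $-2$, $-1$, $0$ or $1$. None of these is congruent to a number in $[2,r-3]$. So the search defining $R^*(n,w)$ stops at $p$, and $R^*(n,w)=z$. Thus $c_*(z+w)\neq c_*(w)$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:pi}
Let $A$ be good. If $A$ is $\Pi^0_3$, then $c_\Pi$ is not constant on $FS^{\leq3}(A)$. If $A$ is $\Pi^0_4$, then $c_\Pi\times c_*$ is not constant on $FS(A)$.
\end{theorem}

\begin{proof}
For the first claim, use Lemmas \ref{lem:reveal}(1) and \ref{lem:pi} with $X=\emptyset''$. For the second, use Lemmas \ref{lem:drift} and \ref{lem:pi} with $X=\emptyset'''$.
\end{proof}

\section{Coding $\emptyset'''$ with weak apartness}

Fix $i\in\{1,2\}$, and write $X=\emptyset^{(i)}$, $N=N_i$ and $D=D_i$. We construct a coloring $c_i$ such that a good solution which computes $X$ also computes $X'$.

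\subsection*{Strategy}

For a pair $g=(a,b)$ with $a<b$, put
\[
\chi(g)=\begin{cases}1&\text{if }(X\rs b)'\rs a=X'\rs a,\\0&\text{otherwise.}\end{cases}
\]
The coding of $\emptyset'$ in \cite{BHS} counts the gaps at which the analogous approximation has not yet settled. To imitate it, we test each gap against the guesses carried by the part of the number that follows the gap.

This produces many error terms, and we do not try to cancel them. Each of them will be either independent of the summand that we vary, or computable from $X$. A solution that already computes $X$ can subtract the latter.

\subsection*{Construction}

For $a<b$ and a string $\tau$ of length $a$, let $h_{a,b,\tau}(\sigma)=1$ if
\[
|\sigma|\geq b,\qquad\tau\preceq\sigma,\qquad\sigma'\rs a=(\sigma\rs b)'\rs a,
\]
and let $h_{a,b,\tau}(\sigma)=0$ otherwise. If $g=(a,b)$ is a gap of $w$, let $w_g$ be the sum of those powers $2^t$ in the binary expansion of $w$ with $t\geq b$. Define
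\[
c_i(w)=\sum_{g=(a,b)\text{ a gap of }w}h_{a,\,b,\,\kappa_i(b,\mu(w))\rs a}\,N(w_g)\pmod 3.
\]
This is a recursive coloring with values in $(\mathbb Z/3)^{\{0,1\}^2}$.

For $g=(a,b)$, write $h_g$ for $h_{a,b,\tau}$ with $\tau=\kappa_i(b,\infty)\rs a$. Each $h_g$ is recursive, and $K$ computes an index for it from $g$. Call $g$ \emph{exact} if $\kappa_i(b,\infty)\rs a=X\rs a$.

\subsection*{Verification}

\begin{lemma}\label{lem:jump}
If $A$ is good, $X\leq_TA$, and $c_i$ is constant on $FS^{\leq5}(A)$, then $X'\leq_TA$.
\end{lemma}

\begin{proof}
Take an $(i,3)$-regular sequence $(x_k)$ in $A$, and put $w_k=x_k+x_{k+1}+x_{k+2}$. All congruences below are modulo $3$. By \eqref{eq:sum}, for each $g$,
\begin{equation}\label{eq:tail}
h_gN(w_k)\equiv-d_{h_g}\qquad\text{for all large }k.
\end{equation}

\smallskip\noindent\textbf{Step 1.} \emph{There are $a_0$ and $\Delta\not\equiv0$ such that}
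\begin{equation}\label{eq:chi}
d_{h_g}=[0,0]+\chi(g)\Delta\qquad\text{\emph{for every exact} }g=(a,b)\text{ \emph{with} }a\geq a_0.
\end{equation}

Fix one of the five positions in \eqref{eq:cross}, and let $\sigma_{k,l}$ be the corresponding string of $(x_k,x_l)$. Its length is at least $\lambda(x_k)$. Apply regularity to the maps that take the first $m$ bits of $\sigma$ and of $\sigma'$. We get sets $\sigma_\infty$ and $\sigma^\infty$ such that for each $m$,
\[
\sigma_{k,l}\rs m=\sigma_\infty\rs m\quad\text{and}\quad(\sigma_{k,l})'\rs m=\sigma^\infty\rs m\qquad\text{for all large }k<l.
\]
Call the position \emph{correct} if $\sigma_\infty=X$ and $\sigma^\infty=X'$. The position $\beta$ is correct.

Let $g=(a,b)$ be exact, and consider the eventual value of $h_g(\sigma_{k,l})$. For a correct position it is $\chi(g)$. If $\sigma_\infty\neq X$, it is $0$ as soon as $a$ exceeds a point of disagreement. In the remaining case, $\sigma_\infty=X$ and $\sigma^\infty\neq X'$. Here $\sigma^\infty\supseteq X'$, because each halting computation with oracle $X$ eventually appears on $\sigma_{k,l}$. So there is $e\in\sigma^\infty\setminus X'$. Since $(X\rs b)'\subseteq X'$, the eventual value is $0$ as soon as $a>e$.

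Thus there is $a_0$ such that for exact $g$ with $a\geq a_0$, the eventual value is $\chi(g)$ at the correct positions and $0$ at the others. If $\chi(g)=0$, then $d_{h_g}=[0,0]$. If $\chi(g)=1$, then $d_{h_g}$ is a vector $d$ independent of $g$. It has the form in Lemma \ref{lem:trace} with $\beta=1$, so $d\not\equiv[0,0]$. Take $\Delta=d-[0,0]$.

\smallskip\noindent\textbf{Step 2.} \emph{After increasing $a_0$, there is an $X$-recursive function $E$ with the following property. If $g=(a,b)$, $a\geq a_0$ and $\lambda(v)\geq b$, then}
\begin{equation}\label{eq:E}
h_gN(v+w_k)\equiv E(g,v)-d_{h_g}\qquad\text{\emph{for all large} }k.
\end{equation}

For large $k$, the number $x_k$ is far from $v$, and $D(v,w_k)=D(v,x_k)$ is given by \eqref{eq:cross}. The strings $\beta,\gamma,\delta,\varepsilon$ there can be computed from $v$ using $X$. The remaining string is $\alpha=\alpha_i(x_k)\rs\mu(v)$. For large $k$ it equals $\alpha_\infty\rs\mu(v)$, where $\alpha_\infty$ is the limit from Step 1 for the position $\alpha$.

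If $\alpha_\infty=X$, then $\alpha=\beta$. Otherwise fix $p$ with $\alpha_\infty(p)\neq X(p)$. Increase $a_0$ so that $a_0>p$ and $\kappa_i(b,\infty)(p)=X(p)$ for all $b\geq a_0$. Then $\alpha$ does not extend $\kappa_i(b,\infty)\rs a$, and so $h_g(\alpha)=0$.

In either case, the eventual value $E(g,v)$ of $h_gN(v)+h_gD(v,w_k)$ can be computed from $g$ and $v$ using $X$. Now \eqref{eq:E} follows from \eqref{eq:tail}.

\smallskip\noindent\textbf{Step 3.} Let $y\in A$ with $\lambda(y)\geq a_0$. Call $z\in A$ \emph{admissible for} $y$ if $y\ll z$ and the pair $g_{y,z}=(\mu(y),\lambda(z))$ is exact. \emph{Given $y$ and admissible $z_1,z_2$, the oracle $X$ can decide whether $\chi(g_{y,z_1})=\chi(g_{y,z_2})$.}

Let $z$ be admissible and let $k$ be large, so that in particular $K_{\mu(w_k)}\rs\lambda(z)=K\rs\lambda(z)$. The numbers $y+z+w_k$ and $z+w_k$ lie in $FS^{\leq5}(A)$, so they have the same color. The gaps of $z+w_k$ contribute equally to the two colors. The contributions of the other gaps therefore satisfy
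\[
\sum_{g\text{ a gap of }y}h_gN(y_g+z+w_k)+h_{g_{y,z}}N(z+w_k)\equiv0.
\]
Substituting \eqref{eq:E} and then \eqref{eq:chi} gives
\[
\chi(g_{y,z})\Delta\equiv\Bigl(E(g_{y,z},z)+\sum_{g\text{ a gap of }y}E(g,y_g+z)\Bigr)-\Bigl([0,0]+\sum_{g\text{ a gap of }y}d_{h_g}\Bigr).
\]
The first bracket can be computed using $X$, and the second does not depend on $z$. Since $\Delta\not\equiv0$, it suffices to compare the first brackets for $z_1$ and $z_2$.

\smallskip\noindent\textbf{Step 4.} \emph{$A$ computes $X'$.}

Admissibility is decidable from $A$, because $X\leq_TA$. For each $y$, almost all $z\in A$ are admissible. Also $\chi(\mu(y),b)$ is nondecreasing in $b$ and eventually equal to $1$. If $\lambda(y)\geq m$ and $\chi(g_{y,z})=1$, then $X'\rs m=(X\rs\lambda(z))'\rs m$. So it is enough to find such a pair $y,z$ from $m$, using $A$.

Suppose first that for all but finitely many $y\in A$, every admissible $z$ has $\chi(g_{y,z})=1$. Then take $y$ beyond these exceptions with $\lambda(y)\geq\max(m,a_0)$, and any admissible $z$.

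Otherwise, infinitely many $y\in A$ have an admissible $z$ with $\chi(g_{y,z})=0$. Using Step 3, search for $y\in A$ with $\lambda(y)\geq\max(m,a_0)$ and admissible $z_1,z_2$ such that $\lambda(z_1)<\lambda(z_2)$ and $\chi(g_{y,z_1})\neq\chi(g_{y,z_2})$. The search succeeds, and monotonicity gives $\chi(g_{y,z_2})=1$.
\end{proof}

\begin{theorem}\label{thm:code}
If $A$ is good and $c_1\times c_2$ is constant on $FS^{\leq5}(A)$, then $\emptyset'''\leq_TA$.
\end{theorem}

\begin{proof}
A good set computes $\emptyset'$. Apply Lemma \ref{lem:jump} with $i=1$ and then with $i=2$.
\end{proof}

\section{Unsolvabilities without apartness}

The following lemma combines \cite[Lemma 4.1]{Liao} with the coloring used in \cite[Section 3]{CKLZ} to code $\emptyset'$.

\begin{lemma}\label{lem:good}
There is a recursive coloring $c_0$ in eight colors such that every solution to $c_0$ for $\HT^{\leq2}$ is good.
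\end{lemma}

\begin{proof}
Let $\ell(w)$ be the number of steps of $w$ with $e_k<\lambda(w)$. Let $c_0(w)$ record the parities of $\mu(w)$, $\lambda(w)$ and $\ell(w)$, and let $A$ be a solution.

The sum of two elements of $B^n$ lies in $B^{n+1}$, so $\mu$ is injective on $A$. Among three numbers with $\lambda$ equal to $t$, two are congruent modulo $2^{t+2}$, and their sum has $\lambda$ equal to $t+1$. So $A$ has weak apartness.

Suppose that $x\in A$ is not long. Choose $y\in A$ with $x\ll y$ and $K_{\lambda(y)}\rs\lambda(x)=K\rs\lambda(x)$. In $x+y$, the step from $\mu(x)$ to $\lambda(y)$ has $e_k<\lambda(x)$, and no later step does. Hence $\ell(x+y)=\ell(x)+1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:bounded}]
Let
\[
c=c_0\times c_\Sigma\times c_\Pi\times c_*\times c_1\times c_2.
\]
By Lemma \ref{lem:good}, every solution to $c$ for $\HT^{\leq2}$ is good. Parts (1) and (3) of Theorem \ref{thm:bounded} now follow from Theorem \ref{thm:sigma}, part (2) from Theorem \ref{thm:pi}, and part (4) from Theorem \ref{thm:code}.

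A solution for $\HT$ is a solution for every $\HT^{\leq k}$. So it computes $\emptyset'''$ and is not $\Sigma^0_4$. By Theorem \ref{thm:pi}, it is not $\Pi^0_4$ either.
\end{proof}

\section{Open Questions}

The main problem is still whether every recursive coloring has an arithmetic solution. Our argument does not iterate as it stands. Lemma \ref{lem:cross} relies on the fact that a correct approximation to $K\rs\mu(x)$ is never changed by later digits. Recursive approximations to $\emptyset''$ lack this property, and we have no substitute for it. The next cases are the following.

\medskip\noindent{\bfseries Question 1}: Is there a recursive coloring without $\Delta^0_5$ solutions for $\HT$? Is there one all of whose solutions compute $\emptyset^{(4)}$?

\medskip
Lemma \ref{lem:drift} uses sums of unbounded length, and the passage from arbitrary sets to good sets uses extra colors.

\medskip\noindent{\bfseries Question 2}: Can $\Pi^0_4$ solutions be excluded for $\HT^{\leq k}$ with some fixed $k$? Can they be excluded for $\HT$ with two colors?

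\medskip
Finally, we do not know whether the lengths in Theorem \ref{thm:bounded} can be reduced.

\medskip\noindent{\bfseries Question 3}: Is there a recursive coloring all of whose solutions for $\HT^{\leq2}$ compute $\emptyset''$?

\end{document}
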